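\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\numberwithin{equation}{section}

\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cir}{circ}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\ep}{\varepsilon}
\newcommand{\EE}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\mm}{\mathfrak m}
\newcommand{\err}{\mathfrak r}
\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1. #2}}

\title[Entire minimizers for 3D Ginzburg--Landau]{Classification of entire minimizers of the three dimensional Ginzburg--Landau energy}
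\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider maps $u:\R^3\to\C$ that minimize the Ginzburg--Landau energy under compactly supported perturbations. They describe the core of a vortex filament in an extreme type-II superconductor. We prove that every such map is either constant or, up to a rigid motion, the straight vortex of degree one. Nothing is assumed about the growth of the energy, the zero set, or the behavior at infinity. The proof rests on a splitting of the energy on large spheres into a vortexless part, the line tension of the filaments, and their interaction. As a consequence, the zero set of a minimizer in a three dimensional sample is a regular curve away from the boundary when the core size is small.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{The problem and earlier work}
A type-II superconductor in a strong enough magnetic field is threaded by vortex filaments, thin tubes around which the phase of the order parameter winds. In the Ginzburg--Landau theory their radius is a small parameter $\ep$. As $\ep\to0$, the vorticity of minimizers converges weakly to a current of least mass \cite{Riv,LR,ABO}. Such results do not say what a minimizer looks like at the scale $\ep$, nor even that its zero set is a curve.

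Magnifying the sample by a factor $1/\ep$ removes the boundary, the field, and any continuous pinning. What remains is the energy
$$
E(u;\Omega)=\int_\Omega e(u),\qquad e(u)=\frac12|\nabla u|^2+W(u),\qquad W(u)=\frac14(1-|u|^2)^2 .
$$
We use the following terminology.
\begin{itemize}[leftmargin=*]
\item A map $u\in H^1_{\mathrm{loc}}(\R^d,\C)$ is an \emph{entire minimizer} if $E(u;B)\le E(v;B)$ for every ball $B$ and every $v\in H^1(B,\C)$ with $v=u$ on $\partial B$. Unless stated otherwise, $d=3$.
\item The \emph{current} is $j=j(u)=(iu,\nabla u)$, where $(\cdot,\cdot)$ is the real scalar product of $\C$. The matrix $\nabla u\otimes\nabla u$ has entries $(\partial_ku,\partial_lu)$.
\item The \emph{vortex set} is $Z=\{|u|\le1/2\}$, and $q=1-|u|^2$.
\item $V=f(\varrho)e^{i\theta}$ is the planar vortex of degree one, with $f(0)=0$, $f'(0)>0$, and $f(\infty)=1$. A \emph{straight vortex} is the map $x\mapsto V(x_1,x_2)$ composed with a rigid motion of $\R^3$.
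\end{itemize}

The planar problem was solved by Shafrir \cite{Sha}, Mironescu \cite{Mir}, and Sandier \cite{San}, building on \cite{BMR}.
\begin{theoremA}\label{thm:2d}
The nonconstant entire minimizers in $\R^2$ are exactly the maps $e^{ic}V(\cdot-x_0)$ and their conjugates.
\end{theoremA}
By slicing, straight vortices are entire minimizers in $\R^3$. Whether there are others is the analogue, for complex-valued maps, of De Giorgi's problem for minimizers of the Allen--Cahn energy \cite{Sav}. The closest result is due to Sandier and Shafrir \cite{SS}. They proved that an entire minimizer is constant if
$$
\liminf_{R\to\infty}\frac{E(u;B_R)}{R\log R}<2\pi,
$$
the threshold being the value for a straight vortex. Pigati and Stern \cite{PS} obtained sharp density bounds for general solutions. Minimality cannot be dropped from the question, since there are entire solutions with helical filaments \cite{DDMR}. In bounded domains, moreover, minimizers may have several filaments that collapse onto one line \cite{CJ}.

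Symmetry is known for related models: for entire minimizers from $\R^3$ to $\R^3$ with linear energy growth \cite{MP}, for the self-dual abelian Higgs model when the density at infinity is close to one \cite{DHP}, and for the degree-one Dirichlet problem in a ball \cite{CLWY,IN}. To our knowledge, for maps from $\R^3$ to $\C$ the bound $E(u;B_R)=O(R\log R)$ was not known, and the classification was open even assuming $E(u;B_R)\sim2\pi R\log R$. We obtain the classification without any assumption.

\subsection{\texorpdfstring{$\ep$}{epsilon}-level estimates on spheres}
Our energy splitting on spheres resembles the strategy used by D\'iaz-Vera and Rom\'an \cite{DVR}, following \cite{Rom}, to estimate the first critical field of a pinned superconductor. They factor out of the order parameter a vortexless state given by a Hodge decomposition, so that the energy splits. They then compare, at fixed $\ep$, the weighted length of the filaments with their coupling to the applied field. Here there is no applied field. Its role is played by the other filaments, and the weight will come from a M\"obius transformation of the ball.

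Given an entire minimizer $u$ and a large radius $R$, we put $\ep=1/R$, $L=\log R$, and $g(\omega)=u(R\omega)$ for $\omega\in S^2$. We let
\begin{gather*}
\Theta=\Theta(R)=\frac{E(u;B_R)}R,\qquad \EE(g)=\int_{S^2}\frac12|\nabla g|^2+\frac{W(g)}{\ep^2},\\
m=1+\int_{\partial B_R}\big(|\partial_ru|^2+W(u)\big)+\frac1R\int_{B_R}W(u),\qquad
m_0=2+\HH^2\big(\partial B_R\cap\{|u|\le\tfrac34\}\big).
\end{gather*}
The number $m$ bounds the amount by which the cone over $g$ fails to be minimizing, and $m_0\le Cm$ bounds the number of vortices of $g$. For a unit vector $\tau$ we define
$$
\mathcal B_\tau=\{|\tau\cdot\omega|<\tfrac35\},\qquad
I_\tau=\int_{S^2}|\tau\times\omega|^2|\nabla g|^2,\qquad
\cir_\tau(g)=\frac1{2\pi}\int_{-1/2}^{1/2}\oint_{\tau\cdot\omega=t}j(g)\,dt,
$$
where the circles are positively oriented around $\tau$. Throughout, $C$ denotes a universal constant.

\begin{theorem}\label{thm:sphere}
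There is a universal $R_0$ such that the following holds for every entire minimizer and every $R\ge R_0$.
\begin{enumerate}[leftmargin=*,itemsep=3pt,label=\normalfont(\arabic*)]
\item $\Theta\le CL\big(\|\nabla g\|_{L^{3/2}(S^2)}+\ep\EE(g)\big)+C$.
\item For every unit vector $\tau$, $\|\nabla g\|^2_{L^{3/2}(\mathcal B_\tau)}\le C\big(m+\sqrt{mI_\tau}\big)$.
\item Assume $\Theta+m\le L^3$ and let $\mm=m+m_0^2\log m_0$. Then there are a unit vector $\tau$ and an integer $N\ge0$ such that
$$
I_\tau\le C\mm,\qquad |\cir_\tau(g)-N|\le\frac{C\mm}L,\qquad |\Theta-2\pi NL|\le C(m+m_0^2\log L).
$$
\end{enumerate}
\end{enumerate}
\end{theorem}

Item (3) says that the filaments crossing a nearly conical sphere form one bundle along a diameter, because otherwise they could be reconnected and shortened. It is essential that the bound on $I_\tau$ contains no factor $\log L$. Item (2) says that a thin bundle cannot carry a large circulation, because it would gain energy by spreading. Competitors built from the vortices and the phase of $g$ already appear in \cite{SS}.

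\subsection{Behavior at infinity and main result}
These estimates determine entire minimizers at large scales. We write $\theta_\tau$ for the azimuth around the oriented line $\R\tau$, and $\HH^1_\tau$ for the length measure on that line.

\begin{theorem}\label{thm:blowdown}
\begin{enumerate}[leftmargin=*,itemsep=3pt,label=\normalfont(\arabic*)]
\item Every entire minimizer satisfies, for all $x\in\R^3$ and $R\ge2$,
\begin{equation}\label{universal}
E(u;B_R(x))\le CR\log R,\qquad q(x)\le C\big(1+\dist(x,Z)\big)^{-2}.
\end{equation}
\item Let $u_k$ be entire minimizers with $|u_k(0)|\le1/2$, let $R_k\to\infty$, and put $U_k=u_k(R_k\,\cdot)$. Along a subsequence there is a unit vector $\tau$ such that
$$
\frac{\nabla U_k\otimes\nabla U_k}{\log R_k}\,dx\rightharpoonup\pi(\mathrm{Id}-\tau\otimes\tau)\HH^1_\tau,
$$
while $|U_k|\to1$ and $j(U_k)\to\nabla\theta_\tau$ locally uniformly in $\R^3\setminus\R\tau$.
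\end{enumerate}
\end{theorem}

We call $\tau$ the \emph{axis} of the blow-down. That the line has multiplicity one follows from a balance of forces. A bundle of $N$ filaments has tension $\pi N\log R$, whereas the flow around it adds $\pi N^2$ to the tension for each unit of $\log R$. We can now state our main result.

\begin{theorem}\label{thm:main}
Every entire minimizer $u:\R^3\to\C$ is a constant of modulus one or a straight vortex.
\end{theorem}

It has the following consequence for superconductors with continuous pinning.

\begin{corollary}\label{cor:zeros}
Let $\Omega\subset\R^3$ be open, let $a:\Omega\to(0,1]$ be continuous, and let $A_\ep$ be divergence-free with $\ep\|A_\ep\|_{L^\infty}\to0$. Assume that $|u_\ep|\le1$ and that $u_\ep$ minimizes
$$
\int_\Omega|(\nabla-iA_\ep)u|^2+\frac1{2\ep^2}(a-|u|^2)^2
$$
under compactly supported perturbations. For every open $\Omega'\Subset\Omega$ and all small $\ep$, the differential of $u_\ep$ has rank two at each zero in $\Omega'$. In particular, $\{u_\ep=0\}\cap\Omega'$ is an embedded $C^1$ curve, possibly empty or disconnected.
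\end{corollary}

\subsection*{Outline of the paper}
Section \ref{sec:prelim} collects pointwise bounds and conservation laws. In Section \ref{sec:blowdown} we deduce Theorem \ref{thm:blowdown} from Theorem \ref{thm:sphere}. Section \ref{sec:main} contains the proofs of Theorem \ref{thm:main} and Corollary \ref{cor:zeros}. Theorem \ref{thm:sphere} is proved in Section \ref{sec:sphere}, which relies only on Section \ref{sec:prelim}.

\section{Pointwise bounds and conservation laws}\label{sec:prelim}
An entire minimizer is a smooth solution of $-\Delta u=qu$. Every entire solution satisfies $|u|\le1$ (see \cite{Far}), so all derivatives of $u$ are bounded by universal constants. The class of entire minimizers is therefore compact in $C^2_{\mathrm{loc}}$. The first inequality below is due to Smyrnelis \cite{Smy}.

\begin{lemma}\label{lem:pointwise}
We have $|\nabla u|^2\le q$, $|\nabla q|\le Cq$, and $|\nabla u\otimes\nabla u-j\otimes j|\le Cq^2$.
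\end{lemma}
\begin{proof}
The equation gives
$$
\Delta q=2|u|^2q-2|\nabla u|^2,\qquad \Delta|\nabla u|^2=2|\nabla^2u|^2-2q|\nabla u|^2+|\nabla q|^2 .
$$
Thus $P=|\nabla u|^2-q$ satisfies $\Delta P\ge2|u|^2P$. Passing to a limit of translates, we may assume that $\sup P$ is attained. If it were positive, $P$ would be constant near a maximum point. Then $u=0$ and $P=-1$ there, which is absurd. Hence $P\le0$ and $|\Delta q|\le2q$. Harnack's inequality and the interior gradient estimate give $|\nabla q|\le Cq$. The last claim follows from $|u|^2\nabla u\otimes\nabla u=j\otimes j+\frac14\nabla q\otimes\nabla q$.
\end{proof}

The current $j$ and the stress tensor $T=e(u)\mathrm{Id}-\nabla u\otimes\nabla u$ are divergence-free, and $\operatorname{tr}T=e(u)+2W(u)$. Testing $\diver T=0$ with $x$ gives the monotonicity formula
\begin{equation}\label{monotonicity}
R\Theta'(R)=\int_{\partial B_R}e(u)-\Theta(R)=\int_{\partial B_R}|\partial_ru|^2+\frac2R\int_{B_R}W(u).
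\end{equation}
In particular $\EE(g)\le\Theta+2m$. Let $E_\ep(U)=\int_{B_1}\frac12|\nabla U|^2+\ep^{-2}W(U)$. By minimality and scaling,
\begin{equation}\label{minimality}
E_\ep(U)\ge\Theta\ge\EE(g)-2m\qquad\text{whenever }U=g\text{ on }S^2 .
\end{equation}
We also need the $\eta$-ellipticity theorem \cite[Theorem 2]{BBO}; see also \cite{Riv,LR}.
\begin{theoremA}\label{thm:eta}
There are $\eta_0,r_0>0$ such that every entire solution with $|u(x)|\le3/4$ satisfies $E(u;B_r(x))\ge\eta_0r\log r$ for all $r\ge r_0$.
\end{theoremA}

\section{Energy growth and blow-down}\label{sec:blowdown}
This section is devoted to Theorem \ref{thm:blowdown}.

\subsection{Universal bounds}
\begin{proof}[Proof of Theorem \ref{thm:blowdown}, item {\normalfont(1)}]
By translation we may center all balls at the origin. We divide the proof into four steps.

\step{1}{Proving that $\Theta\le CL^2$.}
Write $E(R)=E(u;B_R)$. We have $\EE(g)\le E'(R)$ and $\EE(g)\le C\ep^{-2}$. Hence Theorem \ref{thm:sphere}(1) gives $E(R)\le C_1R\big(1+L\sqrt{E'(R)}\big)$. If $R_1\ge R_0$ and $E(R_1)\ge4C_1R_1$, then $E'/E^2\ge(CR_1\log R_1)^{-2}$ on $[R_1,2R_1]$. Integrating, we find $E(R_1)\le CR_1\log^2R_1$.

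\step{2}{Proving that $\Theta\le CL$.}
Let $\Theta^+=\Theta+R^{-1}\int_{B_R}W(u)$ and $n=\Theta^+/L$. Then $\Theta\le\Theta^+\le2\Theta$ and $n\le CL$, and \eqref{monotonicity} gives $d\Theta^+/dL=m-1$. We claim that there is a universal $n_0\ge1$ such that, for $R$ large,
\begin{equation}\label{dichotomy}
m\le1+3n\quad\Longrightarrow\quad n\le n_0 .
\end{equation}
Assume $n\ge1$ and $m\le4n$. Then $I_\tau\le2\EE(g)\le CnL$ for every $\tau$. The bands $\mathcal B_{e_1},\mathcal B_{e_2},\mathcal B_{e_3}$ cover $S^2$, so items (1) and (2) of Theorem \ref{thm:sphere} give $n\le C(n^2L)^{1/4}$. That is, $n\le C\sqrt L$.

Now take $\tau$ and $N$ from item (3). Since $\mm\le Cn^2\log(2n)$ and $n\le C\sqrt L$, we have for large $R$
$$
\cir_\tau(g)\ge\frac{\Theta}{2\pi L}-\frac{Cn^2\log L}{L}\ge\frac n{8\pi}.
$$
On the other hand, item (2) and the bound $I_\tau\le C\mm$ give
$$
\cir_\tau(g)^2\le C\|\nabla g\|^2_{L^{3/2}(\mathcal B_\tau)}\le Cn^{3/2}\sqrt{\log(2n)} .
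$$
This proves \eqref{dichotomy}. Consequently $dn/dL>2n/L$ wherever $n>n_0$. If $n>n_0$ at one large radius, then $n$ grows at least like a multiple of $L^2$ from there on. This contradicts Step 1, and the first bound in \eqref{universal} follows.

\step{3}{Bounds on the vortex set and on the current.}
We use a covering argument as in \cite{LR,BBO}. Let $R$ be large and $x\in B_R$ with $|u(x)|\le3/4$. By \eqref{monotonicity} and Step 2, there is $r\in[R^{1/4},R^{1/2}]$ with $\int_{B_{5r}(x)}W(u)\le Cr$. Vitali's lemma selects disjoint balls $B_{r_i}(x_i)$ of this kind whose fivefold enlargements cover all such $x$. By Theorem \ref{thm:eta}, $\sum r_i\le CE(2R)/L\le CR$. Therefore
\begin{equation}\label{volume}
|B_R\cap\{|u|\le3/4\}|\le CR .
\end{equation}

Let $\hat\jmath=j/\max(|u|^2,1/4)$. Its curl is bounded and supported in $Z$, and $|j-\hat\jmath|\le Cq^{3/2}$. For $R\ge2$ put $J_R(x)=Rj(Rx)$ and $\hat J_R(x)=R\hat\jmath(Rx)$. Then
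\begin{equation}\label{divcurl}
\diver J_R=0,\qquad\|\curl\hat J_R\|_{L^1(B_1)}\le C,\qquad\int_{B_1}|J_R-\hat J_R|^{4/3}\le CR^{-2/3}L .
\end{equation}
We write $-\Delta J_R=\curl\curl\hat J_R+\curl\curl(J_R-\hat J_R)$ and use Newtonian potentials and the Calder\'on--Zygmund inequality. This shows that, in $B_1$, $J_R$ is a harmonic field plus a field of $L^{4/3}$ norm at most $C$. Thus $b(R)=\|J_R\|_{L^1(B_1)}=R^{-2}\int_{B_R}|j|$ satisfies
$$
b(tR)\le Ct\,b(R)+Ct^{-2}\qquad\text{for }0<t\le1/2 .
$$
Fix $t$ with $Ct\le1/2$ and iterate towards large radii, where $b(R)\le C\sqrt L$ by Step 2. We obtain
\begin{equation}\label{current}
b(R)\le C,\qquad\|J_R\|_{L^{4/3}(B_{1/2})}\le C .
\end{equation}

\step{4}{Estimates away from $Z$.}
Suppose that $B_d\cap Z=\emptyset$ with $d$ large, and write $u=\rho e^{i\varphi}$ in $B_d$. Then
\begin{equation}\label{polar}
\diver(\rho^2\nabla\varphi)=0,\qquad-\Delta(1-\rho)+\rho(1+\rho)(1-\rho)=\rho|\nabla\varphi|^2 .
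\end{equation}
By \eqref{current}, the mean oscillation of $\varphi$ on $B_d$ is at most $C$. By the De Giorgi--Nash theorem, its oscillation on unit balls centered in $B_{d/2}$ is at most $Cd^{-\alpha}$, with $\alpha\in(0,1)$ universal. Since $\rho$ is uniformly Lipschitz, $|\nabla\varphi|\le Cd^{-\alpha}$ in $B_{d/2}$. The maximum principle for the second equation and Lemma \ref{lem:pointwise} give $q+|\nabla q|\le Cd^{-2\alpha}$ in $B_{d/4}$. Hence $\rho^2(d\,\cdot)$ is bounded in $C^\alpha(B_{1/4})$, and Schauder's estimate yields $|\nabla\varphi|\le C/d$ in $B_{d/8}$. The maximum principle now gives $q(0)\le Cd^{-2}$.
\end{proof}

In particular, $u$ is constant if $Z=\emptyset$. We record one more consequence of \eqref{universal} and Lemma \ref{lem:pointwise}. If a ball $B$ stays at a fixed positive distance from $Z/R$, then
\begin{equation}\label{holder}
\|q(R\,\cdot)\|_{L^\infty(B)}=O(R^{-2}),\qquad\|q(R\,\cdot)\|_{C^{1/2}(B)}=O(R^{-3/2}).
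\end{equation}
By \eqref{polar}, $J_R$ is then bounded in $C^{1/2}_{\mathrm{loc}}(B)$.

\subsection{Blow-down at conical scales}
Let $|u(0)|\le1/2$. We say that $R$ is \emph{$\delta$-conical} if $R\ge1/\delta$ and $\Theta(R/\delta)-\Theta(\delta R)\le\delta\log R$. A sequence $(u_k,R_k)$ is \emph{conical} if $R_k$ is $\delta_k$-conical for $u_k$, with $\delta_k\to0$.

\begin{lemma}\label{lem:conical}
Let $(u_k,R_k)$ be conical, $L_k=\log R_k$, and $U_k=u_k(R_k\,\cdot)$. Along a subsequence there are a unit vector $\tau$ and an integer $N\ge1$ such that
$$
\frac{R_k^2}{L_k}e(u_k)(R_kx)\,dx\rightharpoonup\pi N\HH^1_\tau,\qquad
\frac{R_k^2}{L_k}T_k(R_kx)\,dx\rightharpoonup\pi N\,\tau\otimes\tau\,\HH^1_\tau .
$$
Moreover, $|U_k|\to1$, and $j(U_k)\to N\nabla\theta_\tau$, locally uniformly off $\R\tau$. The latter convergence also holds weakly in $L^{4/3}_{\mathrm{loc}}(\R^3)$.
\end{lemma}
\begin{proof}
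Let $\nu$ and $T_\infty$ be limits of the two sequences of measures. By \eqref{monotonicity}, for each $M>1$,
\begin{equation}\label{radial}
\int_{B_{MR_k}\setminus B_{R_k/M}}|\partial_ru_k|^2+\int_{B_{MR_k}}W(u_k)=o(R_kL_k).
\end{equation}
Together with \eqref{volume}, this provides $R_k'\in[R_k,2R_k]$ at which $m=o(L_k)$ and $m_0\le C$. We apply Theorem \ref{thm:sphere}(3) there and pass to a subsequence. We get $\tau$ and $N$ such that, at the radius $R_k'$,
$$
I_\tau=o(L_k),\qquad\cir_{\tau_k}(g)\to N\ \text{ with }\tau_k\to\tau,\qquad\Theta/L_k\to2\pi N .
$$
Theorem \ref{thm:eta} shows that $N\ge1$.

Let $\omega=x/|x|$, $h(\omega)=|\tau\times\omega|^2$, and $H_k(r)=\int_{\partial B_r}h\,\omega\cdot T_k\omega$. Testing $\diver T_k=0$ with $h\omega$ gives
$$
rH_k'(r)=\int_{\partial B_r}h\big(|\partial_ru_k|^2+2W(u_k)\big)-(\partial_ru_k,\nabla_{S^2}h\cdot\nabla u_k).
$$
We know that $H_k(R_k')=o(L_k)$. By \eqref{radial} and the Cauchy--Schwarz inequality, $H_k=o(L_k)$ uniformly on $[R_k/M,MR_k]$. Integrating in $r$, we see that $\nu$, and hence $T_\infty$, is supported on $\R\tau$.

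A divergence-free vector measure supported on $\R\tau$ is a constant multiple of $\tau\HH^1_\tau$. We apply this to the rows of the symmetric matrix $T_\infty$. Since $\operatorname{tr}T_\infty=\nu$ and $\Theta(R_k)/L_k\to2\pi N$, the two limits are as stated.

By Theorem \ref{thm:eta}, $Z_k/R_k$ eventually avoids any compact set disjoint from $\R\tau$. By \eqref{current} and \eqref{holder}, along a subsequence $j(U_k)$ converges in the two stated senses to a field $J$. By \eqref{divcurl}, $\diver J=0$ and $\curl J$ is a measure supported on $\R\tau$. Thus $\curl J=2\pi N'\tau\HH^1_\tau$ for some $N'$. The field $J-N'\nabla\theta_\tau$ is harmonic in $\R^3$ and its $L^1(B_r)$ norm is $O(r^2)$, so it vanishes. Finally, $N'=\lim\cir_{\tau_k}(g)=N$.
\end{proof}

\subsection{Balance of tension}
We now use a Hamiltonian identity, in the spirit of \cite{Gui}, over a long range of scales.

\begin{proof}[Proof of Theorem \ref{thm:blowdown}, item {\normalfont(2)}]
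We split the proof into two steps.

\step{1}{The tension and its increments.}
For a unit vector $\tau$ let
$$
\mathbf F(R,\tau)=\int_{\partial B_R\cap\{x\cdot\tau>0\}}T\omega=\int_{B_R\cap\{x\cdot\tau=0\}}T\tau .
$$
The two integrals agree because $\diver T=0$. Let $\tau(R)$ be the direction of $\int_{B_R}x\times j$, chosen arbitrarily if this vector vanishes. Put $\mathcal F(R)=|\mathbf F(R,\tau(R))|$.

Consider a sequence as in Lemma \ref{lem:conical}, and drop the index $k$. Since $\int_{B_1}x\times\nabla\theta_\tau=|B_1|\tau$, both $\tau(R)$ and $\tau(2R)$ tend to $\tau$. By Lemma \ref{lem:pointwise} and \eqref{holder},
$$
R^2T(Rx)\to N^2\big(\tfrac12|\nabla\theta_\tau|^2\mathrm{Id}-\nabla\theta_\tau\otimes\nabla\theta_\tau\big)\qquad\text{locally uniformly off }\R\tau .
$$
The first formula for $\mathbf F$ shows that replacing $\tau(R)$ or $\tau(2R)$ by $\tau$ costs $o(1)$. The second gives
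$$
\mathbf F(sR,\tau)-\mathbf F(R,\tau)\to\pi N^2(\log s)\,\tau\qquad\text{uniformly for }s\in[1,2].
$$
Averaging the first formula over $s\in[1,2]$ and using Lemma \ref{lem:conical}, we get $\mathbf F(R,\tau)/L\to\pi N\tau$. Hence
\begin{equation}\label{tension}
\frac{\Theta(R)}{L}\to2\pi N,\qquad\frac{\mathcal F(R)}L\to\pi N,\qquad\mathcal F(2R)-\mathcal F(R)\to\pi N^2\log2 .
\end{equation}
Arguing by contradiction, we deduce that there is a small universal $\delta>0$ with the following property. At every $\delta$-conical scale there is an integer $N(R)\ge1$ such that
\begin{equation}\label{increment}
\Big|\frac{\Theta(R)}{2\pi L}-N(R)\Big|\le\frac14,\qquad\mathcal F(2R)-\mathcal F(R)\ge\pi N(R)^2\log2-1 .
\end{equation}
We take $\delta$ so small that $\Theta/(2\pi L)$ changes by less than $1/2$ between such an $R$ and $2R$. Then $N(2R)=N(R)$ whenever both scales are $\delta$-conical.

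\step{2}{Multiplicity one.}
Let $(u_k,R_k)$ be as in the theorem, $t_k=\log_2R_k$, and $0<\alpha<\beta$. The function $\Theta$ is nondecreasing and at most $C\log R$. So, for each $\delta'>0$, the number of integers $i\in[\alpha t_k,\beta t_k]$ such that $2^i$ is not $\delta'$-conical stays bounded as $k\to\infty$.

Taking $\delta'=\delta$, we find $\gamma>0$ and a run $[i_k,i_k']\subset[\alpha t_k,\beta t_k]$ of $\delta$-conical indices with $i_k'-i_k\ge\gamma t_k$. Now let $\delta'\to0$ slowly and shorten the run by $o(t_k)$. We may then assume that both of its endpoints form conical sequences. The integer $N$ is constant along the run, and we may take it independent of $k$. We sum \eqref{increment} and use \eqref{tension} at the endpoints:
$$
(i_k'-i_k)(\pi N^2\log2-1)\le\mathcal F(2^{i_k'})-\mathcal F(2^{i_k})=(i_k'-i_k)\pi N\log2+o(t_k).
$$
This forces $N=1$, so $\Theta(2^{i_k})=(2\pi+o(1))\log2^{i_k}$. We apply this with $(\alpha,\beta)=(1-\sigma,1)$ and $(1,1+\sigma)$, use the monotonicity of $\Theta$, and let $\sigma\to0$. We obtain $\Theta(R_k)/\log R_k\to2\pi$.

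The sequence was arbitrary. Hence every sequence is conical, and Lemma \ref{lem:conical} applies with $N=1$.
\end{proof}

\section{Proof of the main result}\label{sec:main}
We compare $u$ with the straight vortex passing through two well chosen zeros. The idea of proving symmetry through the decay of an excess is also that of \cite{DHP}. The difference is that here the energy is not localized near the filament.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $u$ be nonconstant. Then $Z\neq\emptyset$, and we assume $0\in Z$. Let $Y(R)$ be the smallest eigenvalue of
$$
M(R)=\frac1R\int_{B_R}\nabla u\otimes\nabla u,
$$
and let $v(R)$ be a unit eigenvector for it. By Theorem \ref{thm:blowdown},
\begin{equation}\label{spectrum}
\text{the eigenvalues of }M(R)/\log R\text{ tend to }0,\ 2\pi,\ 2\pi .
\end{equation}
We shall prove that $RY(R)=\min_{|v|=1}\int_{B_R}|v\cdot\nabla u|^2$ tends to zero. This function is nondecreasing, so it then vanishes identically, and $u$ is invariant in some direction. Comparison in long cylinders shows that an invariant entire minimizer is a planar entire minimizer. Theorem \ref{thm:2d} then concludes the proof.

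Below, $R$ runs through an arbitrary sequence tending to infinity, and we extract subsequences freely.

\step{1}{Choice of two zeros.}
For each $R$ we rotate the coordinates so that $v(30R)=\pm e_3$. We choose the sign so that the blow-down at scale $R$ has axis $e_3$. By the one dimensional maximal inequality, there are $h_+\in(3R,4R)$ and $h_-\in(-4R,-3R)$ with
$$
\int_{B_{30R}\cap\{|x_3-h_\pm|<r\}}|\partial_3u|^2\le CrY(30R)\qquad\text{for all }r>0 .
$$
In the plane $x_3=h_\pm$, the map $u$ has degree one on the circle of radius $R$ around the axis. So it has a zero $p_\pm$ in this plane, necessarily at distance $o(R)$ from the axis.

Let $p$ be either of $p_\pm$. We use cylindrical coordinates $(\varrho,\theta,x_3)$, and write $\math C=\{|x_3|\le2\varrho\}$ and $\nabla\varphi=j/|u|^2$. We set
$$
y(r)^2=\frac1r\int_{B_r(p)}|\partial_3u|^2,\qquad
A(r)=r\max_{x\in\mathcal C,\ |x|=r}|\nabla\varphi(p+x)-\nabla\theta(x)| .
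$$
Thus $y(r)^2\le CY(30R)$ for $r\le25R$.

Suppose that $r_1\le R\le r_2$, that $r_1\to\infty$, and that $y(r)^2/\log r\to0$ uniformly on $[r_1,r_2]$. We claim that
\begin{equation}\label{vertical}
\sup_{[r_1,r_2]}A\to0,\qquad\dist(p+x,Z)\ge\frac{|x|}4\quad\text{for }x\in\mathcal C,\ r_1\le|x|\le r_2 ,
\end{equation}
the second statement holding for $R$ large. Indeed, by Theorem \ref{thm:blowdown}, every blow-down around $p$ at scales in $[r_1,r_2]$ has axis $\pm e_3$. The axis is the limit of the direction of $\int_{B_r}x\times j(p+x)\,dx$. This direction is continuous in $r$ and tends to $e_3$ for $r=R$. So the axis is always $e_3$, and \eqref{vertical} follows.

\step{2}{Energy splitting around a straight vortex.}
Let $(\varrho',\theta',z')$ be cylindrical coordinates around the line from $p_-$ to $p_+$, with $z'(p_\pm)=\pm H$. Put $V'=f(\varrho')e^{i\theta'}$ and
$$
\Gamma=\big\{\tfrac12(1+\varrho')\le H-|z'|\le1+\varrho'\big\}.
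$$
This set is a layer around a spindle with tips near $p_\pm$. For $\varrho'\ge10$, its upper and lower halves lie in $p_\pm+\mathcal C\cap B_{10R}$, and there $\varrho'$ is comparable to $|x-p_\pm|$.

Let $10\le r_*\le R^{1/10}$. Assume that on $\Gamma\cap\{\varrho'\ge r_*\}$ we have
\begin{equation}\label{gluinghyp}
\dist(\cdot,Z)\ge\frac{\varrho'}4,\qquad|\nabla\varphi-\nabla\theta'|\le\frac{\varpi(\varrho')}{\varrho'},\qquad
\varpi(r)=\mu_1\Big(\frac Rr\Big)^{1/4}+\frac{\mu_2}{r^{3/4}},
\end{equation}
where $\mu_1,\mu_2\to0$. We claim that
\begin{equation}\label{caccioppoli}
RY(R)\le C(\mu_1^2R+\mu_2^2)+\err,\qquad\err\le Cr_*^3 .
\end{equation}
Moreover, $\err\to0$ if $r_*$ is fixed and $u(p_\pm+\cdot)$ converges in $C^2_{\mathrm{loc}}$ to a constant multiple of $V(x_1,x_2)$.

The circulation of $\nabla\varphi-\nabla\theta'$ on the equator of $\Gamma$ is $o(1)$, hence zero. So $u=|u|e^{i(\theta'+\psi)}$ on $\Gamma\cap\{\varrho'\ge r_*\}$, with $\psi$ single valued. Multiplying $u$ by a constant phase, we make $\psi$ vanish at a point of the equator. Integrating \eqref{gluinghyp} towards the tips gives $|\psi|\le C\varpi(\varrho')$. Near each tip, we interpolate smoothly on $r_*\le\varrho'\le2r_*$ between $\psi$ and one of its values there, and extend it by that constant to $\varrho'\le r_*$. The new function, still called $\psi$, satisfies
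\begin{equation}\label{psibound}
\int_\Gamma|\nabla\psi|^2+\frac{\psi^2}{(1+\varrho')^2}\le C\int_1^{10R}\varpi^2\le C(\mu_1^2R+\mu_2^2).
\end{equation}

Let $\chi=2(H-|z'|)/(1+\varrho')-1$ on $\Gamma$, extended by $1$ inside the spindle and by $0$ outside. Then $\chi=1$ on $B_R$ and $|\nabla\chi|\le C/(1+\varrho')$. With $\zeta=e^{-i\psi}u-V'$, define
$$
u^\beta=e^{i\beta\psi}(V'+\beta\zeta),\qquad\beta\in\{\chi,\,1-\chi,\,1\}.
$$
It is understood that $u^\beta=u$ where $\beta=1$ and $u^\beta=V'$ where $\beta=0$. On a large cylinder, the minimality of $u$ gives $E(u^{1-\chi})\ge E(u)$. Theorem \ref{thm:2d}, applied on each plane $z'=\mathrm{const}$, gives $E(u^\chi)\ge E(V')+\frac12\int|\partial_{z'}u^\chi|^2$. Adding the two inequalities,
\begin{equation}\label{cutpaste}
\frac12RY(R)\le\int_\Gamma e(u^\chi)+e(u^{1-\chi})-e(u)-e(V').
\end{equation}
We now use the exact splitting
\begin{multline*}
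e(u^\beta)=e(V')+j(V')\cdot\nabla(\beta\psi)+\tfrac12|V'+\beta\zeta|^2|\nabla(\beta\psi)|^2\\
+\big[e(V'+\beta\zeta)-e(V')\big]+\big[j(V'+\beta\zeta)-j(V')\big]\cdot\nabla(\beta\psi).
\end{multline*}
The first two terms cancel in \eqref{cutpaste}. By \eqref{psibound}, we obtain \eqref{caccioppoli} with
$$
\err=C\sum_\beta\int_\Gamma|e(V'+\beta\zeta)-e(V')|+|j(V'+\beta\zeta)-j(V')|^2 .
$$
The integrand is bounded, because $|\nabla\psi|\le C$ by \eqref{universal}. For $\varrho'\ge2r_*$ we have $V'+\beta\zeta=\rho_\beta e^{i\theta'}$, where $\rho_\beta=\beta|u|+(1-\beta)f$. By \eqref{universal} and Lemma \ref{lem:pointwise}, applied to $u$ and to $V'$, we have $1-\rho_\beta+|\nabla\rho_\beta|\le C(\varrho')^{-2}$. So the integrand is at most $C(\varrho')^{-4}$ there, and the region $\Gamma\cap\{\varrho'\ge s\}$ contributes at most $C/s$ for $s\ge2r_*$. This gives $\err\le Cr_*^3$. Under the additional assumption, $\zeta\to0$ in $W^{1,\infty}(\Gamma\cap\{\varrho'\le s\})$ for every $s$, so $\err\to0$.

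\step{3}{Proving that $Y(R)\to0$.}
By \eqref{spectrum}, $Y(30R)=o(\log R)$. Hence \eqref{vertical} holds with $r_1=R^{1/10}$ and $r_2=10R$. The line through $p_\pm$ makes an angle $o(1)$ with $e_3$. So \eqref{gluinghyp} holds with $r_*=R^{1/10}$, $\mu_1=o(1)$, and $\mu_2=0$. Then \eqref{caccioppoli} gives $Y(R)\to0$. As the sequence was arbitrary, this is true as $R\to\infty$.

\step{4}{Improved estimate for the phase.}
Let
$$
\lambda^2=\frac1R+\sup_{s\ge R}Y(s),
$$
so that $\lambda\to0$. We have $v(2s)\cdot M(s)v(2s)\le2Y(2s)$. By \eqref{spectrum}, $|v(s)\times v(2s)|\le C\lambda/\sqrt{\log R}$ for $s\ge R$. Summing over the scales up to $s=2^i\cdot30R$, we get
$$
e_3\cdot M(s)e_3\le Y(s)+Ci^2\lambda^2\frac{\log s}{\log R}\le C(1+i)^3\lambda^2 .
$$
Together with Step 1, this gives
\begin{equation}\label{ybound}
y(r)\le C\lambda(1+r/R)^{1/16}\qquad\text{for all }r>0 .
\end{equation}
Thus \eqref{vertical} holds with $r_2=\bar R:=R\lambda^{-8}$ and any $r_1\to\infty$, $r_1\le R$. It follows that there is a fixed $r_*\ge10$ such that, for $R$ large, the bound $A\le1$ and the distance bound in \eqref{vertical} hold on $[r_*,\bar R]$.

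By \eqref{ybound}, $u(p+\cdot)$ converges to an entire minimizer that is independent of $x_3$ and vanishes at the origin. By Theorem \ref{thm:2d} this limit is $e^{ic}V$, the conjugate being excluded by $A(r_*)\le1$. We claim that
\begin{equation}\label{improved}
S:=\max_{[r_*,\bar R]}\frac Aw\to0,\qquad\text{where}\quad w(r)=\lambda\Big(\frac rR\Big)^{1/4}+\lambda\Big(\frac Rr\Big)^{1/4}+r^{-3/4}.
\end{equation}
Note that $y\le Cw$ and $w(sr)\le\max(s^{1/4},s^{-3/4})\,w(r)$.

Suppose that $S\ge c>0$, and let the maximum be attained at $r$. In the rest of this step, constants may depend on $c$. The convergence to $e^{ic}V$ shows that $r\to\infty$. Since $cw(r)\le A(r)\le1$, we also have $r\le CR\lambda^{-4}=o(\bar R)$. The blow-down around $p$ at scale $r$ has axis $e_3$. So
$$
\psi_R(x)=\frac{\varphi(p+rx)-\theta(x)-\mathrm{const}}{A(r)},\qquad\psi_R(e_1)=0,
$$
is eventually single valued on any compact subset of $\{\varrho>0\}$. The choice of $r$ gives $|\nabla\psi_R|\le\max(|x|^{-3/4},|x|^{-7/4})$ on compact subsets of $\mathcal C\setminus\{0\}$, for $R$ large. Put $h_R(x)=rj_3(p+rx)/A(r)$. Then
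\begin{equation}\label{blowupbounds}
|\psi_R(x_1,x_2,0)|\le C\max(\varrho^{1/4},\varrho^{-3/4}),\qquad\int_{B_s}h_R^2\le\frac{s\,y(sr)^2}{A(r)^2}\le Cs^{3/2}\quad(s\ge1).
\end{equation}
With $\rho=|u(p+r\,\cdot)|$, we have off the axis
$$
h_R=\rho^2\partial_3\psi_R,\qquad\diver(\rho^2\nabla\psi_R)=\diver\Big(\frac{1-\rho^2}{A(r)}\nabla\theta\Big).
$$
The first identity and \eqref{blowupbounds} bound $\psi_R$ in $L^2_{\mathrm{loc}}(\{\varrho>0\})$. By \eqref{holder} and $A(r)\ge cr^{-3/4}$, we have $(1-\rho^2)/A(r)\to0$ in $C^{1/2}_{\mathrm{loc}}$. Schauder's estimate then shows that $\psi_R\to\psi_\infty$ in $C^1_{\mathrm{loc}}(\{\varrho>0\})$. Also $h_R\rightharpoonup\partial_3\psi_\infty$ in $L^2_{\mathrm{loc}}(\R^3)$, and
\begin{equation}\label{limitbounds}
\max_{\mathcal C\cap S^2}|\nabla\psi_\infty|=1,\qquad\int_{B_s}\psi_\infty^2\le Cs^{7/2}\quad(s\ge1),
\end{equation}
where the last bound follows by integrating \eqref{blowupbounds} in $x_3$.

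We show that $\psi_\infty$ is harmonic across the axis. Let $\xi\in C_c^\infty(\R^3)$ depend only on $x_3$ near the axis. Both $j$ and $\nabla\theta$ are divergence-free in $\R^3$, so
$$
0=\frac1{A(r)}\int\big(rj(p+rx)-\nabla\theta\big)\cdot\nabla\xi\longrightarrow\int\nabla\psi_\infty\cdot\nabla\xi=-\int\psi_\infty\Delta\xi .
$$
Here we used that the integrand equals $h_R\partial_3\xi$ near the axis. For a general $\xi$, we apply this to
$$
\xi_\delta=\xi-\kappa\Big(\frac{\log\varrho}{\log\delta}\Big)\big(\xi-\xi(0,0,x_3)\big),
$$
where $\kappa$ is smooth, $\kappa=0$ on $(-\infty,1]$, and $\kappa=1$ on $[2,\infty)$. As $\delta\to0$, $\Delta\xi_\delta\to\Delta\xi$ in $L^2$. Hence $\psi_\infty$ is harmonic in $\R^3$. By the second part of \eqref{limitbounds} it grows sublinearly, so it is constant. This contradicts the first part, and \eqref{improved} is proved.

\step{5}{Conclusion.}
Let $S\to0$ be the larger of the two quantities \eqref{improved} associated with $p_\pm$. Let $\theta_\pm$ be the azimuths around the vertical lines through $p_\pm$. The point $3Re_1$ belongs to both cones $p_\pm+\mathcal C$, and $w(R)\le3\lambda$. Thus $|\nabla\theta_+-\nabla\theta_-|\le CS\lambda/R$ at this point, which means that the two vertical lines are within $CS\lambda R$ of each other.

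The line through $p_\pm$ therefore makes an angle at most $CS\lambda$ with $e_3$. Hence $|\nabla\theta'-\nabla\theta_\pm|\le CS\lambda/|x-p_\pm|$ in $p_\pm+\mathcal C$. It follows that \eqref{gluinghyp} holds with the fixed $r_*$ of Step 4, $\mu_1=CS\lambda$, and $\mu_2=CS$. By Step 2,
$$
Y(R)=o(1)\Big(\frac1R+\sup_{s\ge R}Y(s)\Big)\qquad\text{as }R\to\infty .
$$
We take the supremum over all radii larger than $R$ and absorb the last term, which is finite by Step 3. This gives $Y(R)=o(1/R)$, as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:zeros}]
Let $x_\ep\in\Omega'$ be zeros of $u_\ep$ along a sequence $\ep\to0$, and put $\sigma_\ep=a(x_\ep)^{-1/2}$. By their equation, the maps $\sigma_\ep u_\ep(x_\ep+\ep\sigma_\ep\,\cdot)$ are bounded in $W^{2,p}_{\mathrm{loc}}$ for all finite $p$. The rescaled vector potentials tend to $0$ and the rescaled pinning terms tend to $1$, locally uniformly. So a subsequence converges in $C^1_{\mathrm{loc}}$ to an entire minimizer vanishing at the origin. This limit is a straight vortex, whose differential has rank two on its axis.
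\end{proof}

\section{\texorpdfstring{$\ep$}{epsilon}-level estimates on spheres}\label{sec:sphere}
In this section we prove Theorem \ref{thm:sphere}. Each item follows by inserting a competitor in \eqref{minimality}. We write $q=1-|g|^2$. By Lemma \ref{lem:pointwise},
\begin{equation}\label{spherebounds}
|\nabla g|^2\le\frac q{\ep^2},\qquad|\nabla g\otimes\nabla g-j(g)\otimes j(g)|\le\frac{Cq^2}{\ep^2},\qquad\int_{S^2}\frac{q^2}{\ep^2}\le4m .
\end{equation}
The trace of a competitor need not be exactly $g$. Suppose $|U|\le1$ has trace $\tilde g$. We shrink $U$ to $B_{1-\ep}$ and interpolate linearly between $\tilde g$ and $g$ in the remaining shell. This gives
\begin{equation}\label{layer}
\Theta\le E_\ep(U)+C\ep\big(\EE(g)+\|\nabla\tilde g\|_2^2+\ep^{-2}\|g-\tilde g\|_2^2\big).
\end{equation}

\subsection{Projection of the harmonic extension}
We use the averaging device of Hardt, Kinderlehrer, and Lin \cite{HKL}, which was applied to the Ginzburg--Landau energy in \cite{BBM}.

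\begin{proof}[Proof of Theorem \ref{thm:sphere}, item {\normalfont(1)}]
Let $G$ be the harmonic extension of $g$. Then $|G|\le1$. Since the Dirichlet-to-Neumann map is bounded from $W^{1,3/2}$ to $L^{3/2}$ and annihilates constants,
$$
\int_{B_1}|\nabla G|^2=\int_{S^2}(g,\partial_rG)\le C\|\nabla g\|_{L^{3/2}} .
$$
Let $\kappa$ be a cutoff equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,1]$. For $a\in\C$ with $|a|\le1/8$, put
$$
\pi_a(z)=\frac{z-a\kappa(|z|)}{\max(|z-a\kappa(|z|)|,\ep)} .
$$
Then $|\nabla\pi_a|\le C/\max(|z-a|,\ep)$ and $|\pi_a(z)-z|\le C(1-|z|^2)$. Also $|\pi_a(z)|=1$ unless $|z-a|<\ep$. For each $z$, the averages over $a$ of $|\nabla\pi_a(z)|^2$ and of $\ep^{-2}W(\pi_a(z))$ are thus at most $CL$ and $C$. It remains to average \eqref{layer} with $U=\pi_a\circ G$.
\end{proof}

\subsection{Inner variations and the Hopf differential}
\begin{proof}[Proof of Theorem \ref{thm:sphere}, item {\normalfont(2)}]
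We use a stereographic coordinate $z$ that sends $\pm\tau$ to $0$ and $\infty$. Then $\mathcal B_\tau$ becomes $\mathcal B=\{1/2<|z|<2\}$, and $|z||\nabla_zg|=|\tau\times\omega||\nabla_{S^2}g|$. Let
$$
\mathsf H=|\partial_1g|^2-|\partial_2g|^2-2i(\partial_1g,\partial_2g)
$$
be the Hopf differential, and let $\mathcal S$ be the Beurling transform. Take $\nu\in C_c^\infty(\mathcal B,\C)$ with $\|\nu\|_\infty\le1$ and $\|\mathcal S\nu\|_\infty\le1$, and put
$$
X(z)=\frac1\pi\int\nu(w)\Big(\frac1{z-w}+\frac1w\Big)d^2w .
$$
Then $\bar\partial X=\nu$, $\partial X=\mathcal S\nu$, and $|X(z)|\le2|z|$. For $|s|\le1/4$, the map $\Psi_s=\mathrm{id}+sX$ is uniformly bi-Lipschitz on the sphere and conformal outside $\mathcal B$. Hence $g_s=g\circ\Psi_s^{-1}$ satisfies
$$
\EE(g_s)\le\EE(g)-s\operatorname{Re}\int\mathsf H\nu+Cs^2I_\tau+Cm,\qquad\int_{S^2}|\partial_sg_s|^2\le CI_\tau .
$$
Here $Cm$ bounds the potential energy of $g_s$. We insert $U(r\omega)=g_{s(1-r)}(\omega)$ in \eqref{minimality}, and find $s\operatorname{Re}\int\mathsf H\nu\le Cm+Cs^2I_\tau$. Optimizing in $s$, we conclude that for all $\nu\in C_c^\infty(\mathcal B,\C)$,
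$$
\Big|\int\mathsf H\nu\Big|\le Q\max(\|\nu\|_\infty,\|\mathcal S\nu\|_\infty),\qquad Q=C\big(m+\sqrt{mI_\tau}\big).
$$
By the Hahn--Banach theorem, $\mathsf H=\sigma_1+\mathcal S\sigma_2$ in $\mathcal B$, where $\sigma_1,\sigma_2$ are measures of mass at most $Q$. We mollify and use the weak $(1,1)$ bound for $\mathcal S$. This gives $|\mathcal B\cap\{|\mathsf H|>t\}|\le CQ/t$ for all $t>0$, whence $\int_{\mathcal B}|\mathsf H|^{3/4}\le CQ^{3/4}$. By \eqref{spherebounds}, $|\nabla g|^2\le C|\mathsf H|+Cq^2/\ep^2$ in $\mathcal B$, and the result follows.
\end{proof}

\subsection{A single filament and its weighted length}
For $a\in S^2$ let $G_a(\omega)=\log|\omega-a|$, and let $\nabla^\perp=\omega\times\nabla$. We join two points of the sphere by a random perturbation of a hyperbolic geodesic. The randomness will keep different filaments apart. We denote by $\mathbb E$ the average over the unit disc $\D$.

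\begin{lemma}\label{lem:filament}
Let $a,b\in S^2$ with $|a-b|\ge\ep$, and put
$$
c=\frac{|a+b|}2,\qquad\ell=\log\frac{|a-b|}\ep,\qquad\eta=\max(c,L^{-1/2}).
$$
There are a map $v:S^2\setminus\{a,b\}\to S^1$ with $j(v)=\nabla^\perp(G_a-G_b)$, and Lipschitz maps $w^\xi:\overline B_1\to\overline\D$ indexed by $\xi\in\D$, with the following properties.
\begin{enumerate}[leftmargin=*,itemsep=3pt,label=\normalfont(\alph*)]
\item The trace of $w^\xi$ does not depend on $\xi$, equals $v$ outside a set of area $C\ep^2$, and has Dirichlet integral at most $CL$.
\item $|\{|w^\xi|<1\}|\le C\ep^2$ and $\int_{B_1}|\nabla w^\xi|^2\le4\pi(1-c^2/8)\ell+C$.
\item The function $F=\mathbb E|\nabla w^\xi|$ satisfies $\|F\|_2^2\le4\pi\log(1/\eta)+C$ and $\|F\|_{5/2}\le C\eta^{-1/5}$.
\item For each $t\in[\eta,1]$ we can write $F=F'+F''$, with $\|F'\|_2^2\le4\pi\log(1/t)+C$ and $\|F''\|_{5/3}\le Ct^{1/5}$.
\end{enumerate}
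\end{lemma}
\begin{proof}
After a rotation, $a=\Psi(e_3)$ and $b=\Psi(-e_3)$, where $\Psi$ is the M\"obius transformation of $B_1$ given by
$$
\Psi(y)=\frac{(1-|p|^2)y+(1+2p\cdot y+|y|^2)p}{1+2p\cdot y+|p|^2|y|^2},\qquad p\perp e_3,\qquad c=\frac{2|p|}{1+|p|^2}.
$$
Thus $c/2\le|p|\le c$. The conformal factor is $\Lambda=(1-|p|^2)/(1+2p\cdot y+|p|^2|y|^2)$. With $\varrho=|y_1+iy_2|$, it satisfies $\int_{B_1}\Lambda^3=|B_1|$ and
\begin{equation}\label{weight}
\Lambda\le(1-c^2/4)(1+4c\varrho),\qquad\Lambda\le2|a-b|\qquad\text{for }\varrho\le1/4 .
\end{equation}
Let $\kappa\le1/16$ be a small universal constant and $\delta=\ep/(16|a-b|)$. We define
$$
\zeta(y)=y_1+iy_2-\kappa\eta\xi(1-|y|^2),\qquad\tilde w=\frac\zeta{\max(|\zeta|,\delta)},\qquad w^\xi=\tilde w\circ\Psi^{-1},
$$
and $v=e^{i\theta}\circ\Psi^{-1}$. The core $\{|\zeta|<\delta\}$ lies in $\{\varrho\le1/8\}$ and has cross sections of area at most $C\delta^2$. With \eqref{weight} and conformal invariance on $S^2$, this proves (a) and the first part of (b).

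For $s\le3$ we have $\int|\nabla w^\xi|^s=\int\Lambda^{3-s}|\nabla\tilde w|^s$, and likewise for $F$ and $\tilde F=\mathbb E|\nabla\tilde w|$. The factor $\Lambda$ thus acts as a pinning weight. The region $\varrho\ge1/4$ contributes $O(1)$ to all these integrals, so we restrict them to $\varrho\le1/4$.

We have $\nabla\zeta=e_1+ie_2+2\kappa\eta\xi y$. Outside the core, this gives
\begin{equation}\label{gradw}
|\nabla\tilde w|^2\le\frac{1+C\kappa\eta\varrho+C\kappa^2\eta^2}{|\zeta|^2},
\end{equation}
while $|\nabla\tilde w|\le C/\delta$ inside it. On each plane $y_3=\mathrm{const}$ the map $\zeta$ is injective, with Jacobian at least $1-2\kappa\eta\varrho$. Moreover $\varrho\le|\zeta|+\kappa\eta$ and $c\le\eta$. Using $\zeta$ as a variable, we get from \eqref{weight} and \eqref{gradw}
$$
\int\Lambda|\nabla\tilde w|^2\le4\pi(1-c^2/4)(1+C\kappa\eta^2)\log(1/\delta)+C .
$$
Since $\log(1/\delta)=\ell+\log16\le L+C$ and $\eta^2\le c^2+1/L$, this proves (b) for $\kappa$ small.

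Next, $\tilde F\le C\,\mathbb E|\zeta|^{-1}\le C/(\varrho+\eta(1-|y_3|))$. Hence
$$
\int_{\varrho\le\eta/4}\tilde F^2\le C,\qquad\int\tilde F^{5/2}\le C\eta^{-1/2},\qquad\int_{\varrho\le t/4}\tilde F^{5/3}\le Ct^{1/3}.
$$
For $\eta/4\le\varrho\le1/4$ we also have the sharp bound
$$
\Lambda\tilde F^2\le\varrho^{-2}(1+C\varrho+C\eta/\varrho).
$$
This is trivial if $c\ge1/2$. If $c\le1/2$, then $\delta\le\ep$, the region does not meet the core, and the bound follows from \eqref{weight}, \eqref{gradw}, and $|\zeta|\ge\varrho-\kappa\eta$. Thus $\int_{\varrho\ge t/4}\Lambda\tilde F^2\le4\pi\log(1/t)+C$ for $t\in[\eta,1]$. Splitting $\tilde F$ at $\varrho=t/4$ proves (c) and (d).
\end{proof}

\subsection{Energy splitting and reconnection}
\begin{proof}[Proof of Theorem \ref{thm:sphere}, item {\normalfont(3)}]
Our assumption implies that $\EE(g)$, $m_0$, and $\mm$ are bounded by fixed powers of $L$. We proceed in four steps.

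\step{1}{Pairing of the vortices.}
Since $|\nabla g|\le1/\ep$, the set $\{|g|\le1/2\}$ is covered by $Cm_0$ discs of radius $\ep$. Merging them, we obtain disjoint closed geodesic discs $D_i$, with centers $x_i$ and radii $r_i\ge\ep$, such that $\sum r_i\le Cm_0\ep$.

In polar coordinates around $x_i$, write $g/|g|=e^{i(d_i\theta+\phi_i(\theta))}$ on $\partial D_i$, with $\phi_i$ periodic. Then $|d_i|+|\phi_i'|\le Cr_i/\ep$ and $\sum d_i=0$. Let $g_1=g/|g|$ outside the discs, and
$$
g_1=\exp i\Big(d_i\theta+\phi_i(0)+\frac r{r_i}\big(\phi_i(\theta)-\phi_i(0)\big)\Big)\qquad\text{in }D_i .
$$

We list the centers of positive degree as $a_1,\dots,a_K$ and those of negative degree as $b_1,\dots,b_K$, each repeated $|d_i|$ times. Thus $K\le Cm_0$. We order them by repeatedly extracting a closest remaining pair, so that
\begin{equation}\label{greedy}
|a_k-b_k|\le|a_l-b_{l'}|\qquad\text{for }l,l'\ge k .
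\end{equation}
Let $c_k,\ell_k,\eta_k,v_k,w_k^\xi,F_k$ be given by Lemma \ref{lem:filament} for the pair $(a_k,b_k)$. On the sphere, \eqref{greedy} means that $|a_l+b_{l'}|\le2c_k$. We choose $\tau=a_K$, or any $\tau$ if $K=0$. Then, for $l\ge k$,
\begin{equation}\label{aligned}
c_l\le c_k,\qquad\max\big(|a_k-a_l|,\,|b_k-b_l|,\,|a_l-\tau|,\,|b_l+\tau|\big)\le4c_k .
\end{equation}

\step{2}{Splitting of the energy on the sphere.}
The map $g_1\prod\bar v_k$ is Lipschitz from $S^2$ to $S^1$. So $g_1=e^{i\phi}\prod v_k$ for a real Lipschitz function $\phi$, and $e^{i\phi}$ is the vortexless part. Let $G_a^\ep=\max(G_a,\log(\ep/2))$ and
$$
\alpha_k=\nabla^\perp(G^\ep_{a_k}-G^\ep_{b_k}),\qquad J=\nabla\phi+\sum_k\alpha_k .
$$
Outside the discs, $J=j(g)/|g|^2$. In $D_i$, $|J|\le C/\ep+C|d_i|/\max(|\omega-x_i|,\ep)$. Using \eqref{spherebounds} we obtain
\begin{equation}\label{Japprox}
\int_{S^2}\big||J|^2-|\nabla g|^2\big|\le Cm+C\sum_i\frac{r_i^2}{\ep^2}\log\frac{2r_i}\ep\le C\mm .
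\end{equation}

The measure $\Delta G_b^\ep$ is a bounded function plus a uniform measure of mass $2\pi+O(\ep^2)$ on the circle $|\omega-b|=\ep/2$. Therefore, both for $h=1$ and for $h=|\tau\times\omega|^2$,
$$
\int_{S^2}h\,\nabla G_a^\ep\cdot\nabla G_b^\ep=-2\pi h(b)\log(|a-b|+\ep)+O(1).
$$
The second case reduces to the first because $|h-h(b)||\nabla G_b^\ep|\le C$. It follows that, for $k<l$,
\begin{equation}\label{green}
\begin{aligned}
\int h|\alpha_k|^2&=2\pi\big(h(a_k)+h(b_k)\big)\ell_k+O(1),\\
\int h\,\alpha_k\cdot\alpha_l&=2\pi\big(h(a_l)A_{kl}+h(b_l)B_{kl}\big)+O(1),
\end{aligned}
\end{equation}
where
$$
A_{kl}=\log\frac{|b_k-a_l|+\ep}{|a_k-a_l|+\ep},\qquad B_{kl}=\log\frac{|a_k-b_l|+\ep}{|b_k-b_l|+\ep}.
$$
We claim that
\begin{equation}\label{repulsion}
A_{kl},\,B_{kl}\ge\log(1/\eta_k)-C .
\end{equation}
Indeed, \eqref{greedy} gives $|a_k-a_l|\le2|b_k-a_l|$, so $A_{kl}\ge-\log2$. This suffices if $c_k\ge1/2$. If $c_k\le1/2$, then $|b_k-a_l|\ge1$, and $|a_k-a_l|+\ep\le5\eta_k$ by \eqref{aligned}. The same argument applies to $B_{kl}$.

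The fields $\nabla\phi$ and $\alpha_k$ are orthogonal in $L^2$. So \eqref{minimality}, \eqref{Japprox}, and \eqref{green} give
\begin{equation}\label{lower}
2\Theta\ge\|\nabla\phi\|_2^2+4\pi\sum_k\ell_k+4\pi\sum_{k<l}(A_{kl}+B_{kl})-C\mm .
\end{equation}

\step{3}{The reconnected competitor.}
Let $\Phi$ be the harmonic extension of $\phi$. Expanding in spherical harmonics gives $\|\nabla\Phi\|_2^2\le\frac12\|\nabla\phi\|_2^2$. The embedding of $H^{3/2}(B_1)$ in $W^{1,3}(B_1)$ gives $\|\nabla\Phi\|_{5/2}\le C\|\nabla\phi\|_2$. We take $\xi_1,\dots,\xi_K$ independent and uniform in $\D$, and set
$$
U=e^{i\Phi}\prod_kw_k^{\xi_k}.
$$
Its potential energy is at most $CK$. By Lemma \ref{lem:filament}(a), its trace $\tilde g$ satisfies $\|g-\tilde g\|_2^2\le C\ep^2\mm$ and $\|\nabla\tilde g\|_2\le\|J\|_2+CK\sqrt L$. So the last term in \eqref{layer} is at most $1$.

We have $|\nabla U|\le|\nabla\Phi|+\sum|\nabla w_k^{\xi_k}|$. By independence,
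$$
\mathbb E\int|\nabla U|^2\le\|\nabla\Phi\|_2^2+2\sum_k\int|\nabla\Phi|F_k+\sum_k\mathbb E\int|\nabla w_k^\xi|^2+2\sum_{k<l}\int F_kF_l .
$$
Lemma \ref{lem:filament}(d) with $t=1$ gives $\|F_k\|_{5/3}\le C$, so the second term is at most $CK\|\nabla\phi\|_2$. For $k<l$ we split $F_l$ with $t=\eta_k\ge\eta_l$, and get
$$
\int F_kF_l\le\|F_k\|_2\|F_l'\|_2+\|F_k\|_{5/2}\|F_l''\|_{5/3}\le4\pi\log(1/\eta_k)+C .
$$
Averaging \eqref{layer}, we conclude that
\begin{equation}\label{upper}
2\Theta\le\frac34\|\nabla\phi\|_2^2+4\pi\sum_k\Big(1-\frac{c_k^2}8\Big)\ell_k+8\pi\sum_{k<l}\log\frac1{\eta_k}+C\mm .
\end{equation}

\step{4}{Conclusion.}
We compare \eqref{lower} with \eqref{upper} and use \eqref{repulsion}. This yields
\begin{equation}\label{gain}
\|\nabla\phi\|_2^2+\sum_kc_k^2\ell_k+\sum_{k<l}\Big(\Big|A_{kl}-\log\frac1{\eta_k}\Big|+\Big|B_{kl}-\log\frac1{\eta_k}\Big|\Big)\le C\mm .
\end{equation}
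For $h=|\tau\times\omega|^2$ and $l\ge k$, \eqref{aligned} gives $h(a_l)+h(b_l)\le Cc_k^2$. Moreover $c_k^2\log(1/\eta_k)\le C$. Hence \eqref{green} and \eqref{gain} give $\int h|J|^2\le C\mm$. By \eqref{Japprox}, $I_\tau\le C\mm$.

Let $N$ be the number of pairs with $c_k\le1/10$. These pairs have $\ell_k=L+O(1)$. For the remaining ones, $\sum\ell_k\le C\mm$ by \eqref{gain}. Since $\eta_k\ge L^{-1/2}$ and $\log m_0\le C\log L$, the bounds \eqref{lower}--\eqref{gain} imply
$$
|\Theta-2\pi NL|\le C(m+m_0^2\log L).
$$

Finally, $\|j(g)-j(g_1)\|_{L^1}\le\ep^{1/2}$, by \eqref{spherebounds} and the size of the discs. Let $\chi(\omega)$ be the truncation of $\tau\cdot\omega+1/2$ to $[0,1]$. Then
$$
\cir_\tau(g_1)=\sum_k\big(\chi(a_k)-\chi(b_k)\big).
$$
By \eqref{aligned}, each pair with $c_k\le1/10$ contributes exactly $1$. Each remaining pair contributes at most $|a_k-b_k|\le\ep^{1/2}+4\ell_k/L$ in absolute value. Thus $|\cir_\tau(g)-N|\le C\mm/L$.
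\end{proof}

\end{document}
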